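\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}\newcommand{\1}{\mathbf 1}
\newcommand{\cF}{\mathcal F}\newcommand{\cQ}{\mathcal Q}\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}\newcommand{\eps}{\varepsilon}\newcommand{\fm}{\mathfrak m}
\newcommand{\PM}{\mathrm{PM}}\renewcommand{\Re}{\operatorname{Re}}

\title{The exact Fourier decay of Gaussian multiplicative chaos on tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the exact almost sure decay rate of the Fourier coefficients of Gaussian multiplicative chaos on $\T^d$, for all smooth log-correlated covariances, all $d\ge1$ and all $0<\gamma\le\sqrt{2d}$. For $\gamma^2\le d/2$, the largest coefficient in a dyadic annulus satisfies a strong law with an explicit random limit. For $\gamma^2>d/2$, the upper envelope is given by an integral test. In particular, the supremum defining the Fourier dimension is attained if and only if $\gamma^2>d/2$. This answers a question of Orsoni and Verreault.
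\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Let $X$ be a \emph{smooth log-correlated field} on $\T^d=(\R/2\pi\Z)^d$. This means that $X$ is a centered Gaussian field whose covariance is smooth off the diagonal and, near it, equals
$$\log\frac1{|x-y|}+g(x,y)$$
with $g$ smooth. Let $X_\eps$ be a convolution regularization. For $\gamma<\sqrt{2d}$, the Gaussian multiplicative chaos (GMC) $M_\gamma$ is the limit in probability of $e^{\gamma X_\eps-\frac{\gamma^2}2\E X_\eps^2}dx$. For $\gamma=\sqrt{2d}$, these measures are first multiplied by $\sqrt{\log(1/\eps)}$.

Garban and Vargas \cite{GV} began the study of the coefficients $\widehat M_\gamma(m)=\int e^{-im\cdot x}M_\gamma(dx)$. Following \cite{LQT1,LQT2,CLQ}, Orsoni and Verreault \cite[Theorem 1.1]{OV} proved that every subcritical chaos of the above kind has Fourier dimension
$$D=\begin{cases}d-\gamma^2,&\gamma^2\le d/2,\\(\sqrt{2d}-\gamma)^2,&\gamma^2>d/2.\end{cases}$$
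This identifies the decay rate $|m|^{-D/2}$ up to a factor $|m|^{o(1)}$. They list the optimal logarithmic correction as an open problem. We solve it for all parameters, including the critical one, where $D=0$.

\subsection{Main results}
Put
$$\kappa=\frac\gamma{\sqrt{2d}},\qquad c_{\gamma,d}=\pi^{d/2}2^{d-\gamma^2}\frac{\Gamma((d-\gamma^2)/2)}{\Gamma(\gamma^2/2)}\quad(\gamma^2<d).$$
The Fourier transform of $|y|^{-\gamma^2}$ on $\R^d$ is $c_{\gamma,d}|\xi|^{\gamma^2-d}$. In both theorems, $d\ge1$ and $X$ is any smooth log-correlated field on $\T^d$.

\begin{thm}[Gaussian regime]\label{thm:gauss}
Let $0<\gamma^2\le d/2$. Set $\alpha=1/2$ if $\gamma^2<d/2$ and $\alpha=1/4$ if $\gamma^2=d/2$. Then, almost surely,
$$\lim_{N\to\infty}\ \max_{N\le|m|\le2N}\frac{|m|^{D/2}|\widehat M_\gamma(m)|}{(\log|m|)^\alpha}
=\Big(d\,c_{\gamma,d}\int_{\T^d}e^{\gamma^2g(x,x)}M_{2\gamma}(dx)\Big)^{1/2}.$$
\end{thm}

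Here $M_{2\gamma}$ is built from the same field, and it is the critical chaos when $\gamma^2=d/2$. Above this threshold the correction goes in the opposite direction.

\begin{thm}[Frozen regime]\label{thm:frozen}
Let $d/2<\gamma^2\le2d$ and let $h:[1,\infty)\to[1,\infty)$ be nondecreasing. Then, almost surely,
$$\limsup_{|m|\to\infty}|m|^{D/2}\Big(\frac{\sqrt{\log|m|}}{h(\log|m|)}\Big)^{\kappa}|\widehat M_\gamma(m)|
=\begin{cases}0&\text{if }\int_1^\infty\frac{dt}{t\,h(t)}<\infty,\\[1mm]\infty&\text{if }\int_1^\infty\frac{dt}{t\,h(t)}=\infty.\end{cases}$$
The same alternative holds for
$\displaystyle\limsup_{t\to\infty}e^{Dt/2}\big(\sqrt t/h(t)\big)^\kappa\sup_xM_\gamma(B(x,e^{-t}))$.
\end{thm}

The choices $h=1$ and $h(t)=t^\eps$ give the last case of the following consequence.

\begin{cor}[Logarithmic correction]
For $0<\gamma\le\sqrt{2d}$, almost surely,
$$\limsup_{|m|\to\infty}\frac{\log\big(|m|^{D/2}|\widehat M_\gamma(m)|\big)}{\log\log|m|}
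=\begin{cases}1/2,&\gamma^2<d/2,\\1/4,&\gamma^2=d/2,\\-\gamma/(2\sqrt{2d}),&\gamma^2>d/2.\end{cases}$$
Thus $\widehat M_\gamma(m)=O(|m|^{-D/2})$ if and only if $\gamma^2>d/2$.
\end{cor}

\subsection{Comparison with previous work}
The subcritical results of \cite{LQT1,LQT2,CLQ,OV} concern the polynomial exponent. For the circle and $\gamma^2<1/2$, Garban and Vargas \cite{GV} showed that a single rescaled coefficient converges in law to a Gaussian mixture with variance proportional to $M_{2\gamma}(\T)$. Theorem~\ref{thm:gauss} says that the extremes are those of $N^d$ conditionally independent Gaussian variables. To our knowledge, the almost sure envelope was not known for any subcritical $\gamma$, even on the circle.

More is known at $\gamma=\sqrt{2d}$. For $\star$-scale invariant fields in any dimension, Wong \cite{Wong} proved decay of order $(\log|m|)^{-1/2+\eps}$. He also showed that the exponent $1/2$ in the modulus of continuity of \cite{BKNSW} cannot be increased. Cai, Chen, Fang and Guo \cite[Theorem B]{CCFG} then proved the Fourier statement of Theorem~\ref{thm:frozen} for $d=1$, $\gamma=\sqrt2$ and sufficiently regular gauges. That case is theirs. The integral in the test is the one found by Hu \cite{Hu} for the minimum of a branching random walk.

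Several of our tools are borrowed. The finite-range reduction and the coloring of cubes follow \cite{OV}, and martingale type was used for this problem in \cite{LQT1,LQT2}. Comparing the critical martingale with the derivative martingale by conditioning is an idea of \cite{BM,Lac}. Computing a bracket in terms of a second chaos is similar to \cite{Lac3}. Our upper bound at criticality, like that of \cite{CCFG}, discards a positive measure and applies an exponential inequality to the rest.

\subsection{Proof overview}
We reveal the field scale by scale. The coefficients with $|m|\asymp e^n$ are essentially produced at scales close to $e^{-n}$.

In the Gaussian regime, each coefficient is the limit of a continuous martingale. We compute the brackets of these martingales almost surely and uniformly in the frequencies, and then compare with independent Gaussian variables. When $\gamma^2=d/2$, the points where the field is high must first be removed.

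In the frozen regime, a union bound over the $e^{dn}$ frequencies loses a power of $n$. However, a function supported in a cube of side $e^{-(n-s)}$ has only about $e^{ds}$ distinguishable coefficients at frequency $e^n$. We therefore merge cubes in stages, $s=1,2,4,\dots$, and show that at each stage all but boundedly many cubes are negligible (Proposition~\ref{prop:merge}). As a result, the envelope is that of a single heavy ball. Heavy balls are produced by optional stopping.

\subsection{Further questions}
We do not treat the Euclidean domains and hypersurfaces of \cite{OV}, whose logarithmic corrections remain to be found. Nor do we determine the typical size of the maximum over one annulus when $\gamma^2>d/2$.

\subsection{Organization of the paper}
Section~\ref{sec:prelim} contains the model and the common estimates. Sections~\ref{sec:gauss} and~\ref{sec:frozen} prove Theorems~\ref{thm:gauss} and~\ref{thm:frozen}.

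\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and weighted Fourier norms}
Constants in $\lesssim$, and constants denoted by $C$, may depend on fixed parameters but not on scales or frequencies. In almost sure statements they may be random. Integrals in $x$ are over $\T^d$ unless stated otherwise.

Let $\cQ_n$ be the dyadic partition of $\T^d$ into cubes with side in $(e^{-n}/2,e^{-n}]$. These partitions are nested. Color each $\cQ_n$ with a fixed number $C_0$ of colors, so that cubes of the same color are more than $6e^{-n}$ apart. For $R\in\cQ_n$, let $R^*$ be its closed $e^{-n}$-neighborhood. Mollifying the functions $\1_R$ gives a partition of unity $(\chi_R)$ with $\operatorname{supp}\chi_R\subset R^*$ and $|\partial^\beta\chi_R|\lesssim e^{n|\beta|}$.

For $2\le q\le\infty$, set
$$\|F\|_{n,q}=e^{-dn/q}\big\|(1+e^{-n}|m|)^d\widehat F(m)\big\|_{\ell^q(\Z^d)},\qquad
|F|_n=\sum_{|\beta|\le2d}e^{-n|\beta|}\|\partial^\beta F\|_{L^1}.$$
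Write $\|F\|_n=\|F\|_{n,\infty}$ and $\|F\|_\PM=\sup_m|\widehat F(m)|\le\|F\|_n$.

\begin{lem}\label{lem:norms}
The following hold uniformly in $n$ and $q$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\|F\|_{n,q}\lesssim|F|_n$.
\item If $s\le\min\{n,q\}$ and $F$ is supported in a ball of radius $O(e^{-(n-s)})$, then $\|F\|_n\lesssim\|F\|_{n,q}$. In particular, $\|F\|_n\lesssim\|F\|_{n,2n}$ for all $F$ and $n\ge1$.
\item If $r>0$ satisfies $r(m-l)\lesssim(1+|l|)^dr(m)$, then $\sup|\widehat{fF}|/r\lesssim\|f\|_{C^{2d+1}}\sup|\widehat F|/r$.
\item Let $0<D<d$. If $\|F_n\|_n\le\lambda_n$ and $\lambda_n\lesssim(1+|n-j|)^2\lambda_j$ for all $n,j$, then, for $m\ne0$,
$$\sum_ne^{-nD/2}|\widehat F_n(m)|\lesssim|m|^{-D/2}\lambda_{\lfloor\log|m|\rfloor}.$$
\end{enumerate}
\end{lem}

\begin{proof}
Integration by parts gives $|\widehat F(m)|\lesssim(1+e^{-n}|m|)^{-2d}|F|_n$, which implies (i). For (ii), write $F=\chi F$ with a smooth cutoff $\chi$ adapted to the ball. The sequence $(1+e^{-n}|l|)^d|\widehat\chi(l)|$ has $\ell^1$ norm $O(1)$ and $\ell^\infty$ norm $O(e^{-d(n-s)})$. H\"older's inequality in $\widehat F=(2\pi)^{-d}\widehat\chi*\widehat F$ gives $\|F\|_n\lesssim e^{ds/q}\|F\|_{n,q}$. The same convolution formula gives (iii). In (iv), the weights $e^{-nD/2}(1+e^{-n}|m|)^{-d}$ decay geometrically on both sides of $n=\log|m|$.
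\end{proof}

\subsection{Finite-range model}
Fix a nonnegative radial positive-definite $k\in C_c^\infty(B(0,1))$ with $k(0)=1$. Let $X_t(x)$ be the centered Gaussian field with
$$\E[X_t(x)X_r(y)]=\int_0^{t\wedge r}k(e^u(x-y))\,du,$$
where $x-y$ is the shortest representative. All spatial derivatives of $X_t(x)$ are jointly continuous. Let $(\cF_t)$ be the augmented filtration. The increments after time $r$ are independent of $\cF_r$, and their restrictions to sets more than $e^{-r}$ apart are independent. Hence local functionals of cubes of $\cQ_r$ with the same color are independent given $\cF_r$.

The limiting field is smooth log-correlated \cite[Section 2.4]{OV}. Its remainder on the diagonal is $g_0=H(e_1)$, where $e_1$ is a unit vector and
$$H(z)=\int_0^\infty\big(k(e^{-u}z)-1\big)\,du.$$
Set
$$\rho_t=e^{\gamma X_t-\gamma^2t/2},\qquad V_t=2dt-\sqrt{2d}\,X_t,\qquad w_t=e^{dt-V_t},\qquad W_t=\int w_t\,dx.$$
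If $\kappa\ge1/2$, then $D=2d(1-\kappa)^2$ and
\begin{equation}\label{eq:rhoV}
e^{tD/2}\rho_t=e^{dt-\kappa V_t}.
\end{equation}

We use the following known facts, which are local and hence valid on the torus. For $\gamma<\sqrt{2d}$, $\rho_t\,dx\to M_\gamma$ weakly, almost surely \cite{Kah,RV}. At criticality \cite{DRSV1,DRSV2,Lac},
\begin{equation}\label{eq:crit}
\frac{V_tw_t}{\sqrt{\pi d}}\,dx\to M_{\sqrt{2d}}\ \text{ and }\ W_t\to0\ \text{ a.s.},\qquad
\sqrt t\,W_t\to M_{\sqrt{2d}}(\T^d)\ \text{ in probability}.
\end{equation}
All these measures almost surely charge every ball, and they agree with the ones defined by convolution. We write $M=M_\gamma$.

\begin{lem}[Smooth transfer]\label{lem:transfer}
It suffices to prove, for the finite-range model, that almost surely the conclusions of Theorems~\ref{thm:gauss} and~\ref{thm:frozen} hold for $fM$ simultaneously for all smooth $f>0$, with $e^{\gamma^2g}M_{2\gamma}$ replaced by $e^{\gamma^2g_0}f^2M_{2\gamma}$.
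\end{lem}

\begin{proof}
Any two smooth log-correlated fields have the same law after adding to each a suitable independent smooth centered Gaussian field; see \cite[Lemmas 3.1--3.2]{JSW} and the proof of smooth transfer in \cite[Section 2.4]{OV}. Adding such a field $G$, with variance $v(x)$, multiplies $M_\gamma$ by $f_G=e^{\gamma G-\gamma^2v/2}$. It multiplies $e^{\gamma^2g}M_{2\gamma}$ by $e^{\gamma^2v}e^{2\gamma G-2\gamma^2v}=f_G^2$. A statement about all smooth $f>0$ is invariant under this operation and its inverse.
\end{proof}

We work with the model from now on. To control derivatives, put
$$\Xi_{r,t}(x)=\sum_{1\le|\beta|\le2d}e^{-t|\beta|}|\partial^\beta(X_t-X_r)(x)|,\qquad\Xi_t=\Xi_{0,t},$$
so that $\Xi_t\le\Xi_{r,t}+e^{-(t-r)}\Xi_r$. By the covariance formula, each Gaussian variable in this sum has bounded variance and bounded covariance with every $X_u(x)$. The Dudley and Borell--TIS inequalities on the sets $[n,n+1]\times R$, $R\in\cQ_n$, and a union bound show that almost surely
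\begin{equation}\label{eq:crude}
\sup_x\big(|V_t|+\Xi_t\big)\le Ct\quad\text{for all large }t,
\end{equation}
with $C$ deterministic.

The ratio $\rho_{n+1}/\rho_n$ is independent of $\cF_n$, and its derivatives at scale $e^{-n}$ have bounded moments. Let $R\in\cQ_n$, $p\ge1$, and let $\psi$ be smooth and $\cF_n$-measurable. The Leibniz rule and Jensen's inequality give
\begin{equation}\label{eq:cell}
\E\big[|\chi_R\psi(\rho_{n+1}-\rho_n)|_n^p\mid\cF_n\big]\lesssim e^{-dn(p-1)}\int_{R^*}\Big(\rho_n(1+\Xi_n)^{2d}\sum_{|\beta|\le2d}e^{-n|\beta|}|\partial^\beta\psi|\Big)^pdx.
\end{equation}
We write $\Delta_n=e^{nD/2}(\rho_{n+1}-\rho_n)$.

\subsection{Barrier estimates}
A \emph{mark} is a variable $\fm=(1+\Xi_{r_1,t_1}(x)+\Xi_{r_2,t_2}(x))^a$ with deterministic times and a fixed exponent $a$. Let $\mathsf B$ be a Brownian motion with variance $2d$ per unit time. A mark is bounded by a finite sum of terms $Ce^{\pm G}$, where $G$ is one of the normalized derivatives. By the Cameron--Martin formula, every nonnegative functional $F$ of paths on $[0,t-r]$ therefore satisfies
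\begin{equation}\label{eq:tilt}
\E\Big[\frac{w_t(x)}{w_r(x)}\,\fm\,F\big(V_{r+\cdot}(x)-V_r(x)\big)\Big]\lesssim\sup_{\|\varphi\|_\infty\le C}\E[F(\mathsf B+\varphi)],
\end{equation}
where $\varphi$ is deterministic. Thus a mark only moves a barrier by a constant.

For $A\ge1$, an integer $T\ge2$ and $b\ge0$, define
$$E^A_t(x)=\{V_u(x)\ge-A\ \text{for }u\le t\},\qquad E_t(x)=E_t^A(x)\cap\{V_u(x)\ge b\ \text{for }T\le u\le t\}.$$
Let $\cE_t^A$ and $\cE_t$ be their intersections over $x$, and put $\Omega_A=\cE^A_\infty$.

\begin{lem}\label{lem:onepoint}
Let $\lambda>1$ and let $\fm$ be a mark, which may depend on the terminal time. At each point $x$,
\begin{gather}
\E[w_t;E_t^A]\lesssim At^{-1/2},\qquad e^{dt}\E[e^{-\lambda(V_t+A)}\fm;E_t^A]\lesssim Ae^{-A}(1+t)^{-3/2},\label{eq:op1}\\
\sum_{n\ge T}e^{dn}\E[e^{-\lambda(V_n-b)}\fm;E_n]\lesssim Ae^bT^{-1/2},\label{eq:op2}\\
e^{dn}\E[e^{-\lambda(V_n-b)}(1+\Xi_{r,n})^a\1_{E_n}\mid\cF_r]\lesssim\frac{e^bw_r}{n-r}\qquad(T\le r\le n-1).\label{eq:op3}
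\end{gather}
The bound \eqref{eq:op2} also holds with the sum replaced by an integral over $[T,\infty)$.
\end{lem}

\begin{proof}
Let $\mathsf p_s(z,y)$ be the transition density of $\mathsf B$ killed at $0$. The reflection principle gives
$$\mathsf p_s(z,y)\lesssim zy\,s^{-3/2}e^{-(z-y)^2/(4ds)},\qquad \mathsf p_s(z,y)\lesssim\frac ys,\qquad\int \mathsf p_s(z,y)\,dy\lesssim\frac z{\sqrt s}.$$
By the first bound, $\sum_{s\ge1}\mathsf p_s(z,y)\lesssim(1+y)^2$ uniformly in $z$. Also $\int_0^\infty\mathsf p_s(z,y)\,ds\lesssim y$. Now write $e^{dt}e^{-\lambda(V_t-b)}=e^bw_te^{-(\lambda-1)(V_t-b)}$, or the same identity with $-A$ in place of $b$, and apply \eqref{eq:tilt}. The first and third bounds give \eqref{eq:op1}, and the second gives \eqref{eq:op3}. For \eqref{eq:op2}, the Brownian motion survives until time $T$ with probability $O(A/\sqrt T)$. By the Markov property and the summed bounds, the later times contribute a bounded factor.
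\end{proof}

Put $U_n=\sup_{n\le t\le n+1}\big(\|e^{-V_t}\|_\infty+e^{-n}\|\nabla e^{-V_t}\|_\infty\big)$ and
$$\Omega_{T,b}=\{V_t(x)\ge b\text{ and }W_t\le e^{-b}\text{ for all }t\ge T,\ x\in\T^d\}.$$

\begin{lem}\label{lem:barrier}
We have $\PP(\Omega_A)\to1$ as $A\to\infty$. For fixed $A$ and $0\le b\le\log T$,
\begin{gather}
\E[U_{T-1}^2;\cE^A_{T-1}]\lesssim T^{-3/2},\qquad\sum_{n\ge T}\E[U_n^2;\cE_n]\lesssim e^{-b}T^{-1/2},\label{eq:U}\\
\PP(\Omega_A\setminus\Omega_{T,b})\lesssim e^bT^{-1/2}.\label{eq:good}
\end{gather}
For each $\eps>0$, almost surely, $\min V_t>0$ and $W_t\le t^{-1/2+\eps}$ for all large $t$.
\end{lem}

\begin{proof}
Sobolev embedding at scale $e^{-n}$ gives
$$\|F\|_\infty^2+e^{-2n}\|\nabla F\|_\infty^2\lesssim e^{dn}\sum_{|\beta|\le d+1}e^{-2n|\beta|}\|\partial^\beta F\|_2^2.$$
Apply this to the martingale $e^{-dn}w_t$, $n\le t\le n+1$, and use Doob's inequality. We obtain
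$$\E[U_n^2\mid\cF_n]\lesssim e^{dn}\int e^{-2V_n}(1+\Xi_n)^{4d}dx.$$
With Lemma~\ref{lem:onepoint}, this proves \eqref{eq:U}. Decomposing according to the first crossing time gives
$$\PP(\Omega_A^c)\le\sum_ne^{-2A}\E[U_n^2;\cE_n^A]\lesssim Ae^{-A}.$$
In the same way, \eqref{eq:U} shows that $\Omega_A\cap\{\inf_{t\ge T}\min V_t<b\}$ has probability $O(e^b/\sqrt T)$. The maximal inequality gives $\PP(\cE_T^A,\ \sup_{t\ge T}W_t>e^{-b})\le e^b\E[W_T;\cE^A_T]$, and \eqref{eq:good} follows from \eqref{eq:op1}. For the last assertion, take $T$ dyadic and $e^b=T^{1/2-\eps/2}$, and use Borel--Cantelli.
\end{proof}

\subsection{Probabilistic tools}
For a finite sequence $(\xi_i)_{i\ge1}$ and an interval $\mathcal I$ of indices, write $\xi_{\mathcal I}=\sum_{i\in\mathcal I}\xi_i$. The second part of the next lemma is Hoffmann-J\o rgensen's stopping argument \cite{HJ}.

\begin{lem}\label{lem:jumps}
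Let $1<p\le2\le q<\infty$, and let $(\xi_i)$ be an $\ell^q$-valued sequence adapted to $(\cG_i)_{i\ge0}$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If the $\xi_i$ are martingale differences, then, with absolute constants,
$$\E\Big\|\sum\xi_i\Big\|^2\lesssim q\sum\E\|\xi_i\|^2,\qquad
\PP\big(\max_{\mathcal I}\|\xi_{\mathcal I}\|>\eps\big)\lesssim q^{p-1}\eps^{-p}\sum\E\|\xi_i\|^p.$$
\item Suppose that $\varpi$ is $\cG_0$-measurable and $\PP(\max_{\mathcal I\subset(j,\infty)}\|\xi_{\mathcal I}\|>\eps\mid\cG_j)\le\varpi$ for all $j$. Then, with conditional probability at least $1-\varpi^J$ given $\cG_0$, one can remove fewer than $J$ indices so that $\|\xi_{\mathcal I}\|\le\eps$ for every interval $\mathcal I$ avoiding them.
\end{enumerate}
\end{lem}

\begin{proof}
The first inequality is the $2$-smoothness of $\ell^q$; see \cite{Pin}. For the second, split $\xi_i$ according to whether $\|\xi_i\|\le\eps/q$, and recenter both parts. Doob's and Chebyshev's inequalities bound the contribution of the small parts by $Cq\eps^{-2}(\eps/q)^{2-p}\sum\E\|\xi_i\|^p$. Markov's inequality bounds that of the large parts by $C\eps^{-1}(q/\eps)^{p-1}\sum\E\|\xi_i\|^p$.

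For (ii), let $j_0=0$ and let $j_{l+1}$ be the first $j$ such that $\|\xi_{\mathcal I}\|>\eps$ for some $\mathcal I\subset(j_l,j]$. These are stopping times, so $\PP(j_J<\infty\mid\cG_0)\le\varpi^J$. When $j_J=\infty$, remove the finite ones among $j_1,\dots,j_{J-1}$.
\end{proof}

Fix $n$, $J$ and $1<p\le2$. Let $(Z_R)_{R\in\cQ_n}$ be random smooth functions such that $Z_R$ is supported in $R^*$, is determined by the field on $[0,n+1]\times R^*$, and satisfies $\E[Z_R\mid\cF_n]=0$. For $0\le s\le n$ and $Q\in\cQ_{n-s}$, put $Y_Q=\sum_{R\subset Q}Z_R$. Let $\Sigma_s$ be the sum of the $C_0J$ largest values of $\|Y_Q\|_n$, $Q\in\cQ_{n-s}$, and let
$$\Theta_s=\sum_R\E\big[|Z_R|_n^p\mid\cF_{n-s}\big].$$
Note that $\Sigma_0+\Sigma_1\lesssim\max_R|Z_R|_n$ and $\|\sum_RZ_R\|_n\lesssim\Sigma_n$.

\begin{prop}[Merging cubes]\label{prop:merge}
There is $C=C(d,J)$ such that, for $0\le s<s'\le n$ and $\eps>0$,
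$$\PP(\Sigma_{s'}>\Sigma_s+C\eps\mid\cF_{n-s})\le C\min\{1,(s')^{p-1}\eps^{-p}\Theta_s\}^J.$$
\end{prop}

\begin{proof}
Take $q=2s'$ and fix a color of $\cQ_{n-s}$. Order its cubes so that those in the same cube of $\cQ_{n-s'}$ are consecutive. Order the subcubes $R\in\cQ_n$ compatibly. Given $\cF_n$, the $Z_R$ of any one color of $\cQ_n$ are independent and centered. Lemmas~\ref{lem:jumps}(i) and~\ref{lem:norms}(i) thus give
$$\PP\big(\max_{\mathcal I}\|Y_{\mathcal I}\|_{n,q}>\eps\mid\cF_{n-s}\big)\lesssim q^{p-1}\eps^{-p}\Theta_s.$$
The $Y_Q$ of our color are independent given $\cF_{n-s}$, so Lemma~\ref{lem:jumps}(ii) applies. Outside an event of the stated probability, it produces fewer than $J$ exceptional cubes of each color.

Let $Q'\in\cQ_{n-s'}$. Its nonexceptional subcubes form at most $C_0J$ intervals. The sum over each interval has $\|\cdot\|_{n,q}$ norm at most $\eps$ and is supported in $(Q')^*$. By Lemma~\ref{lem:norms}(ii),
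$$\|Y_{Q'}\|_n\le C\eps+\sum_{Q\subset Q'\text{ exceptional}}\|Y_Q\|_n.$$
Sum this over any $C_0J$ cubes $Q'$. There are fewer than $C_0J$ exceptional cubes in all, so they contribute at most $\Sigma_s$.
\end{proof}

We will use the exponential inequality for real continuous local martingales started at zero \cite{RY}:
\begin{equation}\label{eq:exp}
\PP(Y_\infty>a,\ \langle Y\rangle_\infty\le v)\le e^{-a^2/(2v)}.
\end{equation}
The next lemma is a martingale form of Chatterjee's smooth maximum argument \cite{Cha}.

\begin{lem}\label{lem:softmax}
Let $Y^1,\dots,Y^K$, $K\ge2$, be real continuous local martingales started at zero, with $d\langle Y^i,Y^j\rangle_t=\Gamma^{ij}_tdt$. Let $v\ge0$ be continuous and deterministic with $\int_0^\infty v=1$, and set $\mathcal D=\int_0^\infty\max_{i,j}|\Gamma^{ij}_t-\delta_{ij}v(t)|\,dt$. If $G$ is a standard Gaussian vector in $\R^K$ and $0<\eps\le1$, then
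$$\PP\big(\mathcal D\le\eps^2,\ \max_iY^i_\infty<\E\max_iG_i-3\eps\sqrt{\log K}\big)\le K^{-\eps^2/4}.$$
\end{lem}

\begin{proof}
Put $\lambda=\eps^{-1}\sqrt{\log K}$ and $F(y)=\lambda^{-1}\log\sum e^{\lambda y_i}$, so that $0\le F(y)-\max y_i\le\eps\sqrt{\log K}$. Let $u(t,y)=\E F(y+(\int_t^\infty v)^{1/2}G)$. Then $\nabla u$ is a probability vector and $\sum_{i,j}|\partial_{ij}u|\le2\lambda$. On $\{\mathcal D\le\eps^2\}$, It\^o's formula gives
$$F(Y_\infty)\ge u(0,0)+\int_0^\infty\nabla u\cdot dY-\lambda\eps^2,$$
and the stochastic integral has bracket at most $2$. Since $u(0,0)\ge\E\max G_i$, the claim follows from \eqref{eq:exp} with $a=\eps\sqrt{\log K}$.
\end{proof}

\section{The Gaussian regime}\label{sec:gauss}

In this section $\kappa\le1/2$, so $D=d-\gamma^2$. Let $\mu=M_{2\gamma}$ and let $\rho_t^*=e^{-\gamma^2t}\rho_t^2$ be its approximating density. If $\kappa=1/2$, then $\rho^*_t=w_t$.

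Fix $\delta=1/100$ and a smooth even function $\theta$, nondecreasing on $[0,\infty)$, with $\theta=0$ on $[0,1]$ and $\theta=1$ on $[2,\infty)$. Define
$$(a_t,\phi_n)=\begin{cases}(1,\,1),&\kappa<1/2,\\\big(\sqrt{1+t},\ \theta(V_n/n^{1/2-\delta})\big),&\kappa=1/2,\end{cases}
\qquad\mu_n=a_n\phi_n^2\rho_n^*.$$
Write $u=\lceil n^{1/4}\rceil$ and $n'=n-u$. For indices $n\le0$, put $\phi_n=1$ and $\mu_n=0$.

\subsection{The truncated chaos}

\begin{prop}\label{prop:bulk}
Almost surely, for all smooth $f$,
$$\int f\mu_n\,dx\to\int f\,d\mu\qquad\text{and}\qquad\sup_{|m|\ge e^{\sqrt n}}|\widehat{f\mu_n}(m)|\to0.$$
\end{prop}

\begin{proof}
Let $\mu_u^\circ=\rho_u^*$ if $\kappa<1/2$, and $\mu^\circ_u=(\pi d)^{-1/2}V_uw_u$ if $\kappa=1/2$. These densities are eventually positive and converge weakly to $\mu$. By \eqref{eq:crude}, $\|\nabla\mu_u^\circ\|_1\le e^{Cu}$ for large $u$. In view of Lemma~\ref{lem:norms}(iii), it suffices to show that $\|\mu_n-\mu_u^\circ\|_\PM\to0$.

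\smallskip\noindent\emph{The case $\kappa<1/2$.}
Choose $1<p\le2$ with $2\gamma^2p<d$. By \eqref{eq:cell} at parameter $2\gamma$ and the Cameron--Martin formula,
$$\sum_R\E|\chi_R(\rho^*_{n+1}-\rho_n^*)|_n^p\lesssim e^{-n(p-1)(d-2\gamma^2p)}.$$
Apply Lemma~\ref{lem:jumps}(i) to each color, in the norm $\|\cdot\|_{n,2n}$. By Borel--Cantelli, $\|\rho^*_{n+1}-\rho^*_n\|_\PM$ almost surely decays geometrically, which is enough.

\smallskip\noindent\emph{The case $\kappa=1/2$.}
Define
$$G(y)=a_n\operatorname{sgn}(y)\,\theta(y/n^{1/2-\delta})^2,\qquad\Phi_t(y)=\E G(y+\mathsf B_{n-t}),\qquad\mu_{n,t}=\Phi_t(V_t)w_t.$$
Then $\mu_{n,t}=\E[G(V_n)w_n\mid\cF_t]$ for $t\le n$. For large $n$ we have $V_n>0$, so $\mu_{n,n}=\mu_n$.

The function $\Phi_t$ is odd, and each of its derivatives is $O(n^\delta)$. Moreover $G'\ge0$ has integral $2a_n$ and is supported in $|y|\le2n^{1/2-\delta}$. Since the density of $\mathsf B_{n-u}$ is asymptotic to $(4\pi dn)^{-1/2}$ at points of size $o(\sqrt n)$, we get $\Phi_u'(y)\to(\pi d)^{-1/2}$ uniformly for $|y|\le Cu$. By \eqref{eq:crude}, $\|\mu_{n,u}-\mu^\circ_u\|_1\to0$.

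It remains to bound $\mu_{n,n}-\mu_{n,u}$. This is the sum of the terms $\xi_{v,R}=\chi_R(\mu_{n,v+1}-\mu_{n,v})$ over $u\le v<n$ and $R\in\cQ_v$. They satisfy
$$\|\xi_{v,R}\|_{n,2n}\lesssim n^\delta\zeta_{v,R},\qquad\zeta_{v,R}=\sum_{t\in\{v,v+1\}}\int_{R^*}(1+|V_t|)(1+\Xi_t)^{2d}w_t\,dx,$$
and $\zeta_{v,R}$ does not depend on $n$. Let $p=1+\delta$. Jensen's inequality and \eqref{eq:op1}, with $1<\lambda<p$, give $\sum_R\E[\zeta_{v,R}^p;\cE_v^A]\lesssim v^{-3/2}$. Hence $\sum_{v,R}v^{1/3}(\zeta_{v,R}^p+\E[\zeta_{v,R}^p\mid\cF_v])$ is almost surely finite. For large $n$, it follows that
\begin{equation}\label{eq:tail}
\sum_{v\ge u}\sum_R\big(\zeta_{v,R}^p+\E[\zeta_{v,R}^p\mid\cF_v]\big)\le n^{-1/12}.
\end{equation}

Replace $\xi_{v,R}$ by zero if $\sum_{u\le j\le v}\sum_{R'}\E[\zeta_{j,R'}^p\mid\cF_j]>n^{-1/12}$. This condition is $\cF_v$-measurable, and by \eqref{eq:tail} nothing changes for large $n$. For one color, order the pairs $(v,R)$ lexicographically. The modified terms are martingale differences for the filtration $\cF_v\vee\sigma(\xi_{v,R'}:R'\le R)$. Fix $\eps>0$. By Lemma~\ref{lem:jumps}(i), the hypothesis of Lemma~\ref{lem:jumps}(ii) holds with
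$$\varpi=C\eps^{-p}n^{p-1+p\delta-1/12}\lesssim n^{-1/20}.$$
Take $J=21$ and apply Borel--Cantelli. By \eqref{eq:tail}, every term has norm $O(n^{\delta-1/(12p)})=o(1)$. Therefore $\limsup\|\mu_{n,n}-\mu_{n,u}\|_{n,2n}\le C_0J\eps$. Let $\eps\to0$ and use Lemma~\ref{lem:norms}(ii).
\end{proof}

We record a consequence for later use. By the Brownian estimates in Lemma~\ref{lem:onepoint}, the integral of $\sqrt n\,w_n$ over $\{|V_n|\le2n^{1/2-\delta}\}$ has expectation $O(n^{-2\delta})$ on $\Omega_A$. The rest of $\sqrt n\,W_n$ is at most $\int\mu_n\,dx$, with $\mu_n$ defined for $\kappa=1/2$. Since $W$ does not depend on $\gamma$,
\begin{equation}\label{eq:dyadicW}
\sup_j2^{j/2}W_{2^j}<\infty\quad\text{almost surely}.
\end{equation}

\subsection{The discarded part}

\begin{prop}\label{prop:low}
If $\kappa=1/2$, then $\|(1-\phi_{n'})\Delta_n\|_n=O(n^{1/4-\delta/8})$ almost surely.
\end{prop}

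\begin{proof}
We apply Proposition~\ref{prop:merge} with $p=2$ and $Z_R=\chi_R(1-\phi_{n'})\Delta_n$. Put $\fm=(1+\Xi_n+\Xi_{n'})^{8d}$. By \eqref{eq:rhoV} and \eqref{eq:cell},
$$\Theta_0\lesssim\int w_n\,\fm\,\1_{\{|V_{n'}|\le2n^{1/2-\delta}\}}dx.$$
The same formulas and \eqref{eq:op1} give $\sum_R\E[|Z_R|_n^4;\cE_n^A]\lesssim n^{-3/2}$. Thus $\Sigma_0=O(1)$ almost surely.

By \eqref{eq:tilt}, $\int w_n\fm\1_{\{\fm>n^{\delta/8}\}}dx$ has mean $O(n^{-3})$. With Lemma~\ref{lem:barrier}, this gives $\Theta_0\le n^{-1/2+\delta/4}$ for large $n$.

Let $s=\lceil n^{1-\delta}\rceil$. On the $\cF_{n-s}$-measurable event $\{\sup\Xi_{n-s}\le Cn\}$, we have $\Xi_t\le1+\Xi_{n-s,t}$ for $t\in\{n',n\}$ and large $n$. Then \eqref{eq:tilt} gives
$$\Theta_s\lesssim W_{n-s}\sup_y\PP\big(|y+\mathsf B_{s-u}|\le3n^{1/2-\delta}\big)\lesssim W_{n-s}\,n^{-\delta/2}.$$
Hence $\Theta_s\le n^{-1/2-3\delta/8}$ for large $n$.

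With $\eps=n^{1/4-\delta/8}$, both $s\eps^{-2}\Theta_0$ and $n\eps^{-2}\Theta_s$ are eventually at most $n^{-\delta/8}$. Apply Proposition~\ref{prop:merge} to the pairs $(0,s)$ and $(s,n)$, on the events where these bounds hold, with $J>8/\delta$. Borel--Cantelli gives $\Sigma_n\le\Sigma_0+C\eps$ for large $n$.
\end{proof}

\subsection{The brackets}
Fix a smooth $f>0$ and put $\psi_n=f\phi_{n'}$. Consider the continuous martingales
$$I_t(m)=\sum_{n\ge0}\int e^{-im\cdot x}\psi_n\big(\rho_{t\wedge(n+1)}-\rho_{t\wedge n}\big)\,dx.$$
By Proposition~\ref{prop:low} and Lemma~\ref{lem:norms}(iii)--(iv), almost surely,
\begin{equation}\label{eq:MI}
\widehat{fM}(m)=I_\infty(m)+o\big(|m|^{-D/2}(\log|m|)^\alpha\big).
\end{equation}
Let $n=\lfloor t\rfloor$. Since $d\rho_t=\gamma\rho_t\,dX_t$, the bracket $\langle I(m),\overline{I(l)}\rangle$ has density
\begin{gather*}
\Gamma_t(m,l)=\gamma^2e^{-Dt}\int_{\R^d}k(z)e^{ie^{-t}l\cdot z}\,\widehat{F_{t,z}}(m-l)\,dz,\\
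F_{t,z}(x)=e^{-\gamma^2t}(\psi_n\rho_t)(x)\,(\psi_n\rho_t)(x+e^{-t}z).
\end{gather*}
Define the radial Schwartz function
$$\Psi(\xi)=\gamma^2\int_{\R^d}e^{i\xi\cdot z}k(z)e^{\gamma^2H(z)}dz.$$
It is nonnegative, because $k$ and $e^{\gamma^2H}$ are positive definite.

\begin{prop}\label{prop:bracket}
Almost surely, there is a locally bounded function $r_t$ with $\int_n^{n+1}r_t\,dt\to0$ such that, for all $t,m,l$,
$$\big|a_te^{Dt}\Gamma_t(m,l)-\Psi(e^{-t}l)\,\widehat{f^2\mu_{n'}}(m-l)\big|\le r_t(1+e^{-t}|l|)^{-d}.$$
\end{prop}

\begin{proof}
Put $\eps_t=\int_{|z|\le1}\|F_{t,z}-e^{\gamma^2H(z)}\psi_n^2\rho^*_{n'}\|_\PM\,dz$. We first show that almost surely
\begin{equation}\label{eq:epst}
\int_n^{n+1}\eps_t\,dt\le e^{-u/2}\quad\text{for large }n.
\end{equation}
Let $\mathcal H_n\in\cF_{n'}$ be the event that
$$\sup\Xi_{n'}\le Cn,\qquad\int\rho^*_{n'}\,dx\le n,\qquad e^{-dn'}\rho_{n'}^*\le e^{-n^{1/3}}\ \text{ on }\operatorname{supp}\phi_{n'}.$$
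It holds for all large $n$. For the third condition, use $e^{-dt}\rho_t^*=e^{-d(1-2\kappa)^2t-2\kappa V_t}$ and $V_{n'}>0$; when $\kappa=1/2$, use also $V_{n'}\ge(n')^{1/2-\delta}$ on the support.

Factor $F_{t,z}=PS$, where
$$P(x)=e^{-\gamma^2n'}(\psi_n\rho_{n'})(x)\,(\psi_n\rho_{n'})(x+e^{-t}z),\qquad S(x)=e^{-\gamma^2(t-n')}\frac{\rho_t}{\rho_{n'}}(x)\,\frac{\rho_t}{\rho_{n'}}(x+e^{-t}z).$$
On $\mathcal H_n$ we have $|P-\psi_n^2\rho_{n'}^*|\lesssim ne^{-u}\rho_{n'}^*$. The factor $S$ is independent of $\cF_{n'}$, and
$$\E S=\exp\Big(\gamma^2\int_0^{t-n'}(k(e^{-v}z)-1)\,dv\Big)=e^{\gamma^2H(z)}+O(e^{-u}).$$
Thus $F_{t,z}-e^{\gamma^2H(z)}\psi_n^2\rho^*_{n'}$ equals $\psi_n^2\rho_{n'}^*(S-\E S)$, up to an error whose $L^1$ norm has conditional mean $O(n^2e^{-u})$ on $\mathcal H_n$.

Split the main term with the $\chi_R$, $R\in\cQ_{n'}$. Given $\cF_{n'}$, the pieces are centered, and independent within each color. The derivatives of $S$ at scale $e^{-n}$ have second moments $O(e^{Cu})$. On $\mathcal H_n$, those of $\psi_n$ and $\log\rho^*_{n'}$ are bounded. Lemmas~\ref{lem:jumps}(i) and~\ref{lem:norms} with $q=2n$, and Cauchy--Schwarz on each cube, give
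$$\E\big[\|\psi_n^2\rho_{n'}^*(S-\E S)\|_\PM^2\mid\cF_{n'}\big]\lesssim ne^{Cu}e^{-dn'}\int_{\operatorname{supp}\phi_{n'}}(\rho^*_{n'})^2dx\le n^2e^{Cu-n^{1/3}}.$$
Therefore $\E[\eps_t;\mathcal H_n]\lesssim n^2e^{-u}$. Markov's inequality and Borel--Cantelli give \eqref{eq:epst}.

Consider the difference in the statement with $a_{n'}$ in place of $a_t$. It is $O(n\eps_t)$. It is also $O(n^C(1+e^{-t}|l|)^{-2d})$: integrate by parts $2d$ times in $z$, and use \eqref{eq:crude} and
$$e^{-\gamma^2t}\int\rho_t(x)\rho_t(x+e^{-t}z)\,dx\le\int\rho_t^*\,dx=O(1).$$
The geometric mean of these two bounds has the required form, by \eqref{eq:epst}. Finally, $a_t/a_{n'}\to1$ and the masses of $\mu_n$ are bounded, so we may restore $a_t$. On bounded time intervals, integration by parts alone suffices.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:gauss}}
We first identify the constant. The function $e^{-Dt}\Psi(e^{-t}\xi)$ is the Fourier transform in $y$ of
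$$\gamma^2k(e^ty)e^{\gamma^2(t+H(e^ty))}=\partial_t\,e^{\gamma^2(t+H(e^ty))}.$$
The exponential on the right increases from $0$ to $e^{\gamma^2g_0}|y|^{-\gamma^2}$ as $t$ runs over $\R$. Hence
\begin{equation}\label{eq:const}
\int_\R e^{-Dt}\Psi(e^{-t}\xi)\,dt=c_*|\xi|^{-D},\qquad c_*=e^{\gamma^2g_0}c_{\gamma,d}.
\end{equation}

Let $L=\log N$ and $\sigma^2=\int f^2d\mu>0$. Since $0<D<d$, there is $c>0$ such that
$$(a_L/a_t)\,e^{D(L-t)}(1+e^{L-t})^{-d}\lesssim e^{-c|t-L|}.$$
Propositions~\ref{prop:bulk} and~\ref{prop:bracket} therefore give, almost surely as $N\to\infty$,
\begin{equation}\label{eq:key}
\int_0^\infty\max_{m,l}\big|a_LN^D\Gamma_t(m,l)-\1_{\{m=l\}}\sigma^2e^{D(L-t)}\Psi(e^{-t}m)\big|\,dt\to0.
\end{equation}
The maximum is over $N\le|m|,|l|\le2N$ with either $m=l$ or $|m-l|\ge e^{2\sqrt L}$. Recall that $\overline{I(m)}=I(-m)$, and note that $\sqrt{L/a_L}\sim L^\alpha$.

\smallskip\noindent\emph{The upper bound.}
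Take $N=|m|$ and $l=\pm m$ in \eqref{eq:key}. By \eqref{eq:const}, for each angle $\vartheta$, the martingale $(2a_LN^D)^{1/2}\Re(e^{i\vartheta}I(m))$ has total bracket $c_*\sigma^2+o(1)$. Let $y,\eps>0$ be rational. By \eqref{eq:exp}, the probability that this bracket is at most $y$ while the terminal value exceeds $\sqrt{2(d+\eps)yL}$ is at most $|m|^{-d-\eps}$. This is summable over $m$. Using finer and finer finite sets of angles, we obtain
$$\limsup_{|m|\to\infty}|m|^{D/2}(\log|m|)^{-\alpha}|I_\infty(m)|\le(dc_*\sigma^2)^{1/2}.$$

\smallskip\noindent\emph{The lower bound.}
Let $N=(4/3)^j$ and
$$\Lambda=\{m\in\lceil e^{2\sqrt L}\rceil\Z^d:\ m_1>0,\ N\le|m|\le(1+1/L)N\},$$
so that $\log|\Lambda|\sim dL$. For rational $y>0$ and $m\in\Lambda$, put $Y^m=(2a_LN^D/y)^{1/2}\Re I(m)$. The bracket of $Y^m$ and $Y^l$ has density
$$y^{-1}a_LN^D\Re\big(\Gamma_t(m,l)+\Gamma_t(m,-l)\big).$$
Let $v(t)$ be proportional to $e^{D(L-t)}\Psi(e^{L-t}e_1)$. For $m\in\Lambda$, we have $|\Psi(e^{-t}m)-\Psi(e^{L-t}e_1)|\lesssim L^{-1}(1+e^{L-t})^{-d}$. By \eqref{eq:const} and \eqref{eq:key}, the quantity $\mathcal D$ of Lemma~\ref{lem:softmax} converges to $|c_*\sigma^2/y-1|$.

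The probabilities $|\Lambda|^{-\eps^2/4}$ are summable in $j$, and $\E\max G_i\sim\sqrt{2\log|\Lambda|}$. So, almost surely on $\{|c_*\sigma^2/y-1|<\eps^2\}$, we have $\max_\Lambda Y^m_\infty\ge(\sqrt2-4\eps)\sqrt{dL}$ for large $j$. Every large dyadic annulus contains one of the sets $\Lambda$. Letting $\eps\to0$ and $y\to c_*\sigma^2$ gives the matching lower bound.

\smallskip
By \eqref{eq:MI}, the required limit holds for $fM$, almost surely for each fixed $f$. The normalized annular maxima are seminorms in $f$. By the case $f=1$ and Lemma~\ref{lem:norms}(iii), they are bounded by $C\|f\|_{C^{2d+1}}$ uniformly in $N$. The limit thus extends from a countable dense set to all smooth $f>0$, and Lemma~\ref{lem:transfer} applies.\qed

\section{The frozen regime}\label{sec:frozen}

Now let $1/2<\kappa\le1$. Suppose first that the integral in Theorem~\ref{thm:frozen} converges. Then $\sum_j1/h(2^j)<\infty$, and $j=o(h(2^j))$ by monotonicity. Choose $\tilde h_j=o(h(2^j))$ with $\sum1/\tilde h_j<\infty$, and put
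$$h_j=j+\Big(\sum_{i\ge1}2^{-|i-j|/4}/\tilde h_i\Big)^{-1},\qquad j\ge1.$$
Then
\begin{equation}\label{eq:hj}
\sum_j\frac1{h_j}<\infty,\qquad h_j=o(h(2^j)),\qquad j\le h_j\lesssim2^{j/4},\qquad\frac12\le\frac{h_{j+1}}{h_j}\le2.
\end{equation}

\begin{prop}\label{prop:upper}
Almost surely, $|\widehat M(m)|\lesssim|m|^{-D/2}(2^{-j/2}h_j)^\kappa$ whenever $2^{j+1}\le\log|m|<2^{j+2}$.
\end{prop}

To prove this, fix $A$, and put $T=2^j$ and $e^{-b}=h_j/\sqrt T$. For large $j$ we have $0\le b\le\log T$. By \eqref{eq:good}, almost surely on $\Omega_A$, the event $\Omega_{T,b}$ holds for all large $j$.

\subsection{The upper bound for $\kappa<1$}
Choose $1/\kappa<p<2$, and set $\lambda=p\kappa>1$ and $a=2dp$. For $2T\le n<4T$ and $R\in\cQ_n$, let
$$Z_R=e^{\kappa b}\chi_R\Delta_n\,\1_{\bigcap_{x\in R^*}E_n(x)}.$$
On $\Omega_A\cap\Omega_{T,b}$, we have $\sum_RZ_R=e^{\kappa b}\Delta_n$. By \eqref{eq:rhoV} and \eqref{eq:cell},
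$$\Theta_0\lesssim e^{dn}\int e^{-\lambda(V_n-b)}(1+\Xi_n)^a\1_{E_n(x)}\,dx.$$
Thus \eqref{eq:op2} gives
\begin{equation}\label{eq:base}
\sum_{2T\le n<4T}\PP\big(\max_R|Z_R|_n>1\big)\le\sum_{2T\le n<4T}\E\Theta_0\lesssim1/h_j.
\end{equation}

Let $s\in\{1,2,4,\dots,T\}$. We have
$$(1+\Xi_n)^a\lesssim(1+\Xi_{n-s,n})^a+e^{-s}(1+\Xi_{n-s})^a.$$
Conditioning on $\cF_{n-s}$ gives a corresponding bound $\Theta_s\le\Theta_s'+e^{-s}\Theta_s''$. By \eqref{eq:op2} and \eqref{eq:op3}, uniformly in $s$,
\begin{equation}\label{eq:theta}
\sum_{2T\le n<4T}\E[\Theta_s'+\Theta_s'']\lesssim1/h_j,\qquad\Theta_s'\lesssim e^bW_{n-s}/s.
\end{equation}

Apply Proposition~\ref{prop:merge} with $s'=2s$ if $s<T$, and with $s'=n$ if $s=T$. Take $\eps_s=s^{-(2-p)/(2p)}$, so that $(s')^{p-1}\eps_s^{-p}\lesssim s^{p/2}$. Choose $J$ with $(J-1)(1-p/2)\ge2$. On the event $\{W_{n-s}\le e^{-b}\}$, we have $\Theta'_s\lesssim1/s$, and hence
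$$\PP(\Sigma_{s'}>\Sigma_s+C\eps_s\mid\cF_{n-s})\lesssim(s^{p/2}\Theta_s')^J+s^{p/2}e^{-s}\Theta_s''\lesssim s^{-1}(\Theta_s'+\Theta''_s).$$
Take expectations, and sum over $n$ and over dyadic $s$ using \eqref{eq:theta}. The sum of the $\eps_s$ is bounded. Together with \eqref{eq:base}, this shows that, for a constant $C$ independent of $j$,
$$\PP\big(\Omega_A\cap\Omega_{T,b}\cap\{\|\Delta_n\|_n>Ce^{-\kappa b}\text{ for some }2T\le n<4T\}\big)\lesssim1/h_j.$$
Apply Borel--Cantelli and let $A\to\infty$. Almost surely, $\|\Delta_n\|_n\lesssim(2^{-j/2}h_j)^\kappa$ for $2^{j+1}\le n<2^{j+2}$. By \eqref{eq:hj}, Lemma~\ref{lem:norms}(iv) applies, and it proves Proposition~\ref{prop:upper} for $\kappa<1$.

\subsection{The upper bound for $\kappa=1$}
Put $b'=3\log T$. For $c\in\{b,b'\}$ and $t\ge T$, let
$$\nu_t^c(x)=(V_t(x)-c)\,w_t(x)\,\1_{E_t(x)},$$
where $E_t(x)$ is defined with $c$ in place of $b$. For each $x$, this is a nonnegative continuous martingale with differential $\sqrt{2d}\,(V_t-c-1)w_t\1_{E_t}\,dX_t$. Since $\int k(e^ty)\,dy\lesssim e^{-dt}$, the real and imaginary parts of every $\widehat{\nu^c_t}(m)$ have bracket over $[T,\infty)$ at most
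$$\mathcal B^c=C\int_T^\infty e^{dt}\int(1+V_t-c)^2e^{-2V_t}\1_{E_t(x)}\,dx\,dt.$$
By \eqref{eq:op2}, $\E\mathcal B^c\lesssim e^{-c}T^{-1/2}$.

For $c=b$, use Chebyshev's inequality. For $c=b'$, use $\PP(\mathcal B^{b'}>T^{-3})\lesssim T^{-1/2}$, then \eqref{eq:exp} and a union bound. Outside an event of probability $O(1/h_j)$, we obtain
$$|\widehat{\nu^b_\infty}(0)-\widehat{\nu_T^b}(0)|\le\frac{h_j}{\sqrt T},\qquad\max_{|m|\le e^{4T}}|\widehat{\nu^{b'}_\infty}(m)-\widehat{\nu_T^{b'}}(m)|\le\frac1{\sqrt T}.$$

On $\Omega_A\cap\Omega_{T,b}$, we have $\nu_t^b=(V_t-b)w_t$, which converges to $\sqrt{\pi d}\,M$ by \eqref{eq:crit}. Also $\nu_t^b\ge\nu_t^{b'}$ and $\|\nu_T^b-\nu_T^{b'}\|_1\le b'W_T$. For $|m|\le e^{4T}$, it follows that
$$\sqrt{\pi d}\,|\widehat M(m)|\le|\widehat{\nu_\infty^{b'}}(m)|+\widehat{\nu^b_\infty}(0)-\widehat{\nu_\infty^{b'}}(0)\le|\widehat{\nu_T^b}(m)|+2b'W_T+\frac{h_j+2}{\sqrt T}.$$
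If $|m|\ge e^{2T}$, one integration by parts and \eqref{eq:crude} give $|\widehat{\nu^b_T}(m)|\lesssim T^2e^{-T}$. By \eqref{eq:dyadicW} and $j\le h_j$, we have $b'W_T\lesssim h_j/\sqrt T$. Borel--Cantelli completes the proof of Proposition~\ref{prop:upper}.\qed

\subsection{The lower bound}

\begin{prop}\label{prop:heavy}
If $\int_1^\infty dt/(th(t))=\infty$, then almost surely
$$\limsup_{t\to\infty}e^{Dt/2}\big(\sqrt t/h(t)\big)^\kappa\sup_xM(B(x,e^{-t}))=\infty.$$
\end{prop}

\begin{proof}
The function $h(t)\big(1+\int_1^t\frac{dv}{vh(v)}\big)$ is nondecreasing, also has a divergent integral, and its ratio to $h$ tends to infinity. So it is enough to show that the upper limit is almost surely positive.

Fix $\eps>0$. Choose $A$ with $\PP(\Omega_A)>1-\eps$. By \eqref{eq:crit}, choose $c_0\in(0,1)$ with $\PP(W_T<c_0/\sqrt T)<\eps$ for large $T$. For an integer $L\ge2$ to be fixed, put
$$T=L^j,\qquad h_j=h(LT),\qquad e^{-b}=h_j/\sqrt T,\qquad\tau=\inf\{t\ge T:\min V_t\le b\}.$$
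We keep only the indices $j$ with $b\ge0$. The others contribute a finite amount to $\sum1/h_j$, so the remaining series still diverges. Write $\E_T$ and $\PP_T$ for conditioning on $\cF_T$.

\smallskip\noindent\emph{Reaching the level $b$.}
Let $K_1,K_2\ge1$ and $c_1=c_0^2/(16K_1)$. Let $\mathcal K_j\in\cF_T$ be the event that $\cE_T$ holds, $W_T\ge c_0/\sqrt T$, and
\begin{gather*}
\E_T[W_{LT};\tau>LT]\le\frac{c_0}{2\sqrt T},\qquad\E_T[(W_{\tau\wedge LT}-W_T)^2]\le\frac{K_1h_j}T,\\
\PP_T(\tau\le LT,\ U_{\lfloor\tau\rfloor}>K_2e^{-b})\le\frac{c_1}{2h_j}.
\end{gather*}
By \eqref{eq:U}, $\PP(\Omega_A\setminus\cE_T)\lesssim e^{2b}T^{-3/2}\to0$. On $\cE_T$, the three conditional quantities have expectations
$$O\big((LT)^{-1/2}\big),\qquad O(h_j/T),\qquad O(K_2^{-2}/h_j),$$
with constants depending only on $A$ and the model. The first bound is \eqref{eq:op1} and the third is \eqref{eq:U}. The second follows from \eqref{eq:op2}, since $d\langle W\rangle_t\lesssim e^{dt}\int e^{-2V_t}dx\,dt$. By Markov's inequality, we may choose $L$, $K_1$ and $K_2$, in this order, so that $\PP(\mathcal K_j)\ge1-6\eps$ for large $j$.

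Let $\varpi=\PP_T(\tau\le LT)$. On $\mathcal K_j$, optional stopping and Cauchy--Schwarz give
$$W_T/2\le\E_T[W_\tau;\tau\le LT]\le\varpi W_T+(\varpi K_1h_j/T)^{1/2}.$$
Distinguishing whether or not $\varpi\le1/4$, we find $\varpi\ge c_1/h_j$. The event
$$\mathcal H_j=\{\tau\le LT,\ \|\nabla e^{-V_\tau}\|_\infty\le K_2e^{\tau-b}\}\in\cF_{\tau\wedge LT}$$
therefore satisfies $\PP_T(\mathcal H_j)\ge c_1\1_{\mathcal K_j}/(2h_j)$.

The series $\sum\1_{\mathcal K_j}/h_j$ diverges with probability at least $1-6\eps$. Otherwise it would be bounded on an event of probability greater than $6\eps$, while its expectation on such an event is infinite. By L\'evy's conditional Borel--Cantelli lemma, $\mathcal H_j$ occurs infinitely often with probability at least $1-6\eps$.

\smallskip\noindent\emph{Producing a heavy ball.}
On $\mathcal H_j$, let $x_0$ be a measurably chosen minimizer of $V_\tau$, and let $B=B(x_0,e^{-\tau}/(2K_2))$. On $B$ we have $e^{-V_\tau}\ge e^{-b}/2\ge h(\tau)/(2\sqrt\tau)$.

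Let $M^{(\tau)}$ be the chaos of the increments after $\tau$. Then $M=\rho_\tau M^{(\tau)}$; at criticality this follows from \eqref{eq:crit}. By the strong Markov property and scaling, given $\cF_\tau$, the variable $e^{d\tau}M^{(\tau)}(B)$ has the law of $M(B(0,1/(2K_2)))$. It thus exceeds a constant $c_2>0$ with conditional probability at least $1-\eps$. In that case, \eqref{eq:rhoV} gives
$$M(B)\ge c_2\,e^{-D\tau/2}\big(h(\tau)/(2\sqrt\tau)\big)^\kappa.$$
Apply this at the first $j\ge j_0$ for which $\mathcal H_j$ occurs, and let $j_0\to\infty$. The upper limit is positive with probability at least $1-7\eps$, and $\eps$ is arbitrary.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:frozen}}
Let $f>0$ be smooth. Denote by $\mathsf F$ and $\mathsf M$ the two upper limits in the theorem, for the coefficients and for the balls, computed for $fM$. Testing against a product of Fej\'er kernels gives
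$$\sup_x(fM)(B(x,e^{-t}))\lesssim e^{-dt}\sum_{|m|\le e^t}|\widehat{fM}(m)|.$$
Since $D/2<d$ and $h$ is nondecreasing, this implies $\mathsf M\le C\,\mathsf F$.

Suppose that the integral converges. By \eqref{eq:hj}, the envelope in Proposition~\ref{prop:upper} satisfies the hypothesis of Lemma~\ref{lem:norms}(iii). It therefore bounds $\widehat{fM}$ for all smooth $f$ at once. Since $h_j=o(h(2^j))$, we get $\mathsf F=0$, and hence $\mathsf M=0$.

If the integral diverges, Proposition~\ref{prop:heavy} gives $\mathsf M=\infty$ for all smooth $f>0$, and hence $\mathsf F=\infty$. Lemma~\ref{lem:transfer} completes the proof.\qed

\end{document}
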